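\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\Q{{\mathbf Q}}\def\Z{{\mathbf Z}}\def\C{{\mathbf C}}\def\R{{\mathbf R}}
\def\Qb{\bar{\mathbf Q}}
\def\H{{\mathrm H}}\def\U{\mathrm{U}}\def\SU{\mathrm{SU}}
\def\Gal{\mathrm{Gal}}\def\Aut{\mathrm{Aut}}\def\End{\mathrm{End}}
\def\Lie{\mathrm{Lie}}\def\Hdg{\mathrm{Hdg}}\def\Tr{\mathrm{Tr}}\def\Gr{\mathrm{Gr}}
\def\sL{\mathfrak{sl}}\def\g{\mathfrak g}
\def\OO{\mathcal O}\def\PP{\mathcal P}\def\ZZ{\mathcal Z}\def\MM{\mathcal M}
\def\DD{\mathcal D}\def\FF{\mathcal F}\def\GG{\mathcal G}\def\LL{\mathcal L}
\def\adeg{\operatorname{\widehat{deg}}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}

\title[The Hodge locus]{The Hodge locus of superelliptic jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

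\begin{document}
\maketitle

\section{Introduction}

Fix integers $n\ge4$ and $m>n$, and let $\PP_n$ be the variety of monic polynomials of degree $n$ with nonzero discriminant. For $f\in\PP_n(\C)$, let $C_{f,m}$ be the smooth projective curve $y^m=f(x)$, and let $\delta$ be its automorphism $(x,y)\mapsto(x,\zeta_my)$. The $m$-th cyclotomic polynomial, evaluated at $\delta$, is an endomorphism of the jacobian of $C_{f,m}$. We denote the identity component of its kernel by $J^{(f,m)}$. This is a polarized abelian variety of dimension $(n-1)\varphi(m)/2$ with multiplication by $\Z[\zeta_m]$. The polarization makes $\H_1(J^{(f,m)},\Q)$ a Hermitian space of dimension $n-1$ over $\Q(\zeta_m)$. Let $\U$ and $\SU$ be its unitary and special unitary groups, regarded over $\Q$. The Hodge group $\Hdg(J^{(f,m)})$ is contained in $\U$.

Suppose that $m$ is a power of a prime not dividing $n$, and that the Galois group of $f$ is $\mathbf S_n$, or $\mathbf A_n$ with $n\ge5$. Under some congruence conditions, Xue \cite{X} proved that $\Hdg(J^{(f,m)})=\U$. The range $m<n$ had been treated by Xue and Zarhin \cite{XZ1,XZ2}. These theorems give explicit polynomials outside the \emph{Hodge locus}
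\[\ZZ_{n,m}=\{f\in\PP_n(\C)\mid \Hdg(J^{(f,m)})\not\supset\SU\}.\]
They do not tell us how large this locus is, since the polynomials to which they do not apply are dense in $\PP_n(\C)$.

A priori, $\ZZ_{n,m}$ is a countable union of subvarieties. When $m$ is large these are unlikely intersections, and the Zilber--Pink conjecture predicts that finitely many of them suffice. Baldi, Klingler and Ullmo \cite{BKU} control the part of such a locus along which the Hodge structure varies. The isolated points are an arithmetic problem: as Daw and Ren \cite{DR} explain, one needs lower bounds for their Galois orbits. Such bounds are known for CM points \cite{Ts}; see \cite{CLZ} for superelliptic curves. They are also known on certain curves in moduli spaces, usually assumed to be asymmetric or to degenerate \cite{HP1,DO,Pa}. A recent result without such assumptions \cite{OA} concerns abelian surfaces with a CM elliptic factor in one-parameter families.

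We prove that the whole Hodge locus, with its isolated points, is algebraic. Our families have $n-2$ moduli, and their members have potentially good reduction everywhere. For $0<a<m$ prime to $m$, put $n_a=[na/m]$. These are the multiplicities of the eigenvalues of $\delta$ on $\Lie(J^{(f,m)})$. Put
\[s=\#\{a\mid n_a=1\},\qquad c=\sum_{a<m/2}n_a .\]

\begin{thm}\label{main}
For each $n\ge4$ there is an integer $m_0(n)$ with the following property. Let $m>n$ satisfy one of these conditions:
\begin{itemize}
\item[(A)] $m$ is a prime power and $m>n^2$;
\item[(B)] $m\ge m_0(n)$;
\item[(C)] $2s\ge n-2$, $c\ge n-1$, and some prime less than $n$ does not divide $m$.
\end{itemize}
Then $\ZZ_{n,m}$ is a proper Zariski closed subset of $\PP_n$, defined over $\Qb$.
\end{thm}

Thus the nonvanishing of a single polynomial in the coefficients of $f$ can replace the hypothesis on the Galois group.

\begin{cor}\label{conj}
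Let $n,m$ be as in Theorem~\ref{main}, and let $f$ be any point of the dense Zariski open set $\PP_n\setminus\ZZ_{n,m}$. Then $\End(J^{(f,m)})=\Z[\zeta_m]$, and the Mumford--Tate conjecture holds for $J^{(f,m)}$. If $m$ is a power of a prime not dividing $n$, then $\Hdg(J^{(f,m)})=\U$, and the Hodge and Tate conjectures hold for all powers of $J^{(f,m)}$.
\end{cor}

For smaller exponents we obtain the following.

\begin{thm}\label{second}
\begin{itemize}
\item[(i)] Let $m>4n$ be a prime power. For all $f$ outside a proper Zariski closed subset of $\PP_n$, either $\Hdg(J^{(f,m)})\supset\SU$, or $J^{(f,m)}$ has a $\delta$-stable abelian subvariety of dimension $k\varphi(m)/2$ with $2\le k<(n-2)/s$. In particular, the $f\in\ZZ_{n,m}$ for which $J^{(f,m)}$ is simple are not Zariski dense.
\item[(ii)] Let $n\ge5$ and let $m>n$ be odd. Then $\ZZ_{n,m}$ meets every curve or surface in $\PP_n$ defined over $\Qb$ in a Zariski closed subset.
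\end{itemize}
\end{thm}

\begin{rem}
The locus $\ZZ_{n,m}$ contains $x^n-1$ and all decomposable members of $\PP_n$. Some condition on $m$ is necessary: for $(n,m)=(4,5)$ the family dominates a ball quotient, so its CM points are dense. We do not expect the bound in (A) to be optimal. Our proof gives no equations for $\ZZ_{n,m}$, and it does not apply when $m<n$.
\end{rem}

\begin{rem}
Both theorems come from Theorem~\ref{general}, which concerns subvarieties of unitary Shimura varieties. Its proof follows the Pila--Zannier strategy in the form of \cite{HP1,HP2,DR}, and the main point is a height bound. If $n_a=1$, then all but one of the eigenspaces of an extra endomorphism on the corresponding part of homology have pure Hodge type. Such an eigenspace has small Arakelov degree, because its determinant is a CM motive. On the other hand, the tautological line bundle on the variety of all such subspaces is big. This use of a semipositive form and Ax--Schanuel is modelled on the height inequalities of Habegger \cite{Ha} and Dimitrov--Gao--Habegger \cite{DGH}. Heights of CM motives are handled by integral $p$-adic Hodge theory, as in \cite{AGHM,PST}.
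\end{rem}

Section 2 shows that the Hodge group can drop only when extra endomorphisms appear. Section 3 sets up the Shimura variety. Sections 4 and 5 contain the two halves of the height bound. The theorems are proved in Section 6, with the help of two elementary lemmas that we leave to Section 7.

\section{The Hodge Lie algebra}

Let $E$ be a CM field and $N\ge3$. A \emph{signature} is a family of integers $n_\sigma\ge0$, indexed by the embeddings $\sigma:E\to\Qb\subset\C$, with $n_\sigma+n_{\bar\sigma}=N$. We call it \emph{admissible} if
\begin{itemize}
\item[(I)] it takes the values $0$ and $1$;
\item[(II)] whenever $\tau\ne\sigma,\bar\sigma$, there is $\kappa\in\Gal(\Qb/\Q)$ with $n_{\kappa\tau}\notin\{n_{\kappa\sigma},N-n_{\kappa\sigma}\}$.
\end{itemize}
We fix an admissible signature and put
\[s=\#\{\sigma\mid n_\sigma=1\},\qquad c=\frac12\sum_\sigma\min(n_\sigma,n_{\bar\sigma}).\]

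Let $A$ be a polarized complex abelian variety with an action of $\OO_E$. We assume that the Rosati involution induces complex conjugation on $E$, and that $\sigma$ has multiplicity $n_\sigma$ in $\Lie(A)$. Write $V=\H_1(A,\Q)$ and $V_\C=\bigoplus V_\sigma$, and let $\U,\SU$ be the unitary and special unitary groups of $V$. The argument for the next lemma is that of \cite{XZ2,X}.

\begin{lem}\label{hodge}
The group $\Hdg(A)$ contains $\SU$ if and only if $\End^0_E(A)=E$. In that case $\End^0(A)=E$, and $\Hdg(A)/\SU$ depends only on the signature. If moreover $A$ is defined over $\Qb$, it satisfies the Mumford--Tate conjecture.
\end{lem}

\begin{proof}
As $N\ge3$, the $V_\sigma$ are pairwise nonisomorphic simple $\SU$-modules. So $\Hdg(A)\supset\SU$ implies $\End^0(A)=E$. In this case $\Hdg(A)/\SU$ is the Hodge group of $\bigwedge^N_EV$, which is determined by the signature.

Conversely, suppose that $\End_E^0(A)=E$. Choose a CM type $\Phi$ of $E$, and let $\g$ be the image of the complexified Hodge Lie algebra in $\bigoplus_{\sigma\in\Phi}\mathfrak{gl}(V_\sigma)$. It has two properties. First, it acts irreducibly on each $V_\sigma$. Second, for each $\kappa\in\Gal(\Qb/\Q)$ it contains an element $h_\kappa$ that acts on every $V_\sigma$ as a scalar plus a projector of rank $n_{\kappa\sigma}$. Indeed, one takes for $h_\kappa$ a conjugate of the Hodge operator under $\Aut(\C)$.

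Given $\sigma$, condition (I) provides $\kappa$ with $n_{\kappa\sigma}=1$. An irreducible linear Lie algebra that contains a scalar plus a projector of rank one contains the special linear algebra \cite[Prop.~5]{Se}. So $[\g,\g]$ maps onto each $\sL(V_\sigma)$. Suppose it does not map onto $\sL(V_\sigma)\oplus\sL(V_\tau)$ for some $\sigma\ne\tau$ in $\Phi$. Then its image is the graph of an isomorphism, which identifies $V_\tau$ with $V_\sigma$ or its dual. Applied to the traceless parts of the $h_\kappa$, this contradicts (II). Ribet's lemma \cite[pp.~790--791]{Ri1} now gives $[\g,\g]=\bigoplus_\Phi\sL(V_\sigma)$. Hence $\Hdg(A)\supset\SU$.

If $A$ is defined over a number field, the image of its $\ell$-adic Lie algebra, tensored with $\C_\ell$, has the same two properties. The first is Faltings' theorem \cite{Fa}. The $h_\kappa$ are the Hodge--Tate operators for the various embeddings $\Qb\to\C_\ell$, by \cite{Sen}. So the $\ell$-adic monodromy group contains $\SU_{\Q_\ell}$. Its identity component lies in the Mumford--Tate group \cite{De1} and has the same connected center \cite[Thm.~1.3.1]{Va}. Thus the two groups agree.
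\end{proof}

\section{The Hodge locus}

Fix the $\OO_E$-lattice $V_\Z=\H_1(A,\Z)$ with its polarization form $\psi$. Let $\DD$ be the space of $E$-linear complex structures on $V_\R$ that are polarized by $\psi$. A point $z\in\DD$ is determined by $F_z=\H^{0,-1}=\bigoplus F_{z,\sigma}$. For any CM type $\Phi$, the domain $\DD$ is open in its compact dual
\[\check\DD=\prod_{\sigma\in\Phi}\Gr(n_{\bar\sigma},V_\sigma).\]
Let $\pi:\DD\to\MM$ be the quotient by the principal congruence subgroup of level $3$. By (I), the Hermitian space $V$ is definite at one real place. Hence $\MM$ is a smooth projective variety, and there is a compact semialgebraic set $\FF\subset\DD$ with $\pi(\FF)=\MM$. The variety $\MM$ and its universal family $(A_x)_{x\in\MM}$, with the $\OO_E$-action, polarization and level structure, are defined over a number field $K$. We enlarge $K$ when convenient.

For $x\in\MM(\Qb)$, the abelian variety $A_x$ has potentially good reduction everywhere. Otherwise $E$ would act on the rational character group of a nonzero Raynaud torus, and every $\sigma$ would occur in $\Lie(A_x)$.

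Let $\Sigma\subset\MM(\C)$ be the set of $x$ with $\End_E^0(A_x)\ne E$. It is a countable union of closed subvarieties and is stable under $\Aut(\C/K)$. By Lemma~\ref{hodge}, it is the Hodge locus of $\MM$.

We call an $\OO_E$-linear endomorphism $e$ of $A_x$ \emph{special} if it is fixed by the Rosati involution and does not lie in $E$. The symmetric elements span $\End^0_E(A_x)$ over $E$, so special endomorphisms exist exactly when $x\in\Sigma$. A special $e$ is semisimple with real eigenvalues. The multiplicities of its eigenvalues on $V_\sigma$ do not depend on $\sigma$. Put
\[k(e)=N-(\text{the largest of these multiplicities}),\qquad \|e\|=\Tr(e^2\mid V)^{1/2}.\]
For $x\in\Sigma$, let $k(x)\ge1$ be the maximum of $k(e)$ over all special $e$.

\begin{thm}\label{general}
Let $S\subset\MM$ be an irreducible closed subvariety over $\Qb$, with $S\not\subset\Sigma$ and $\dim S<c$. Then the set
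\[\Sigma_S=\{x\in S\cap\Sigma\mid k(x)=1\ \text{ or }\ s\,k(x)\ge\dim S\}\]
is not Zariski dense in $S$.
\end{thm}

\begin{cor}\label{closed}
Let $S\subset\MM$ be a closed subvariety over $\Qb$ with $\dim S\le 2s$ and $\dim S<c$. Then $S\cap\Sigma$ is Zariski closed.
\end{cor}

\begin{proof}
Let $S'$ be an irreducible component of the Zariski closure of $S\cap\Sigma$. It is defined over $\Qb$, and $\Sigma_{S'}=S'\cap\Sigma$ is dense in it. Theorem~\ref{general} forces $S'\subset\Sigma$.
\end{proof}

Until the end of the proof of Theorem~\ref{general}, we fix $S$ as in its statement, defined over $K$.

\begin{lem}\label{ax}
Let $Y\subset\check\DD$ be a closed algebraic subset of codimension at least $\dim S$. Then $\pi$ maps every nonconstant holomorphic disc in $Y\cap\pi^{-1}(S)$ into $\Sigma$.
\end{lem}

\begin{proof}
We may assume that $Y$ is irreducible. The disc lies in a component of $Y\cap\pi^{-1}(S)$ of dimension greater than $\dim Y+\dim S-\dim\MM$. By the Ax--Schanuel theorem \cite[Thm.~1.1]{MPT}, the image of such a component lies in a proper weakly special subvariety $M'$. By definition, $M'$ is the image of $X_1\times\{y\}$ for a Shimura subdatum whose adjoint datum splits as $(H_1,X_1)\times(H_2,X_2)$. Suppose that $M'$ contains a point outside $\Sigma$. By Lemma~\ref{hodge}, $H_1\times H_2$ is then the adjoint group of $\SU$, which is $\Q$-simple. So $M'$ is a point or all of $\MM$, a contradiction.
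\end{proof}

We call $u\in\End_E(V)\otimes_\Q\C$ \emph{splitting} if it is semisimple and nonscalar on every $V_\sigma$. Special endomorphisms are splitting. Put $Y_u=\{z\in\check\DD\mid uF_z\subset F_z\}$. For splitting $u$ we have
\begin{equation}\label{codim}
\operatorname{codim}Y_u\ge c .
\end{equation}
To see this, group the eigenspaces of $u$ in $V_\sigma$ into two nonzero sums $V'$ and $V''$. A $u$-stable subspace is the sum of a subspace of $V'$ and one of $V''$, say of dimensions $p',p''$ and codimensions $q',q''$. These sums have codimension $p'q''+p''q'$ in the Grassmannian. Since $p'+q'$ and $p''+q''$ are positive, this is at least $\min(p'+p'',q'+q'')$.

The next lemma is a case of the geometric Zilber--Pink theorem \cite{BKU}. We prove it directly, with foliations as in \cite{BU}.

\begin{lem}\label{countable}
There is a proper closed subset $Z_1\subset S$, defined over $K$, such that $(S\setminus Z_1)\cap\Sigma$ is countable and consists of algebraic points.
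\end{lem}

\begin{proof}
Consider the vector bundle on $\MM$ with fibres $\End_E\H_1^{\mathrm{dR}}(A_x)$, foliated by the Gauss--Manin connection. Let $X$ be the closed subvariety of pairs $(x,u)$ such that $x\in S$ and $u$ preserves the Hodge filtration. For $y\in X$, let $(R_y,\mathfrak m_y)$ be the local ring at $y$ of the intersection of $X$ with the leaf through $y$. It has positive dimension if and only if $\dim_\C R_y/\mathfrak m_y^j\ge j$ for all $j$. Each of these conditions is Zariski closed, because the Taylor coefficients along the leaf of local equations of $X$ are regular functions of $y$.

So the pairs $y=(x,u)$ with $u$ splitting and $\dim R_y>0$ form a constructible set. Its image in $S$ lies in $\Sigma$, by \eqref{codim} and Lemma~\ref{ax}. As $S\cap\Sigma$ contains no nonempty open subset of $S$, the closure $Z_1$ of this image is proper. For every splitting $u\in\End(V_\Z)$, the set $Y_u\cap\pi^{-1}(S\setminus Z_1)$ is discrete. Hence $(S\setminus Z_1)\cap\Sigma$ is countable. It is also stable under $\Aut(\C/K)$, so its points are algebraic.
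\end{proof}

\section{Heights}

Let $B$ be a polarized abelian variety over $\Qb$. Over a number field where $B$ is semistable, the Lie algebra of its N\'eron model is a Hermitian vector bundle, with metrics given by the Riemann forms. For a subspace $W\subset\Lie(B)$, we write $\adeg W$ for the Arakelov degree of the corresponding saturated subbundle, divided by the degree of the number field. It satisfies $\adeg(W\oplus W')\ge\adeg W+\adeg W'$. Fix a Weil height $h\ge1$ on $\MM$ attached to an ample line bundle $\mathcal N$.

\begin{prop}\label{height}
Let $\Phi$ be a CM type of $E$, and let $0\le w_\sigma\le n_\sigma$ $(\sigma\in\Phi)$ be integers with
\begin{equation}\label{weight}
\sum_{\sigma\in\Phi}w_\sigma n_{\bar\sigma}\ge\dim S .
\end{equation}
There is a proper closed subset $Z_2\subset S$, defined over $\Qb$, such that
\[h(x)\ll\max\Big(1,-\sum_{\sigma\in\Phi}\adeg W_\sigma\Big)\]
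for all $x\in(S\setminus Z_2)(\Qb)$ and all subspaces $W_\sigma\subset\Lie(A_x)_\sigma$ of dimension $w_\sigma$.
\end{prop}

Let $\GG\to\MM$ be the bundle with fibres $\prod_{\sigma\in\Phi}\Gr(w_\sigma,\Lie(A_x)_\sigma)$. Let $\LL$ be the line bundle on $\GG$ with fibres $\bigotimes(\det W_\sigma)^{-1}$, and let $\eta$ be its Chern form for the Hodge metric. Over a point of $\DD$ we identify $\Lie(A_x)$ with $\H^{-1,0}$, so that $W_\sigma\subset V_\sigma$. We equip $V_\sigma$ with the constant Hermitian form $\langle v,w\rangle=\pm i\psi(v,\bar w)$. The sign is chosen so that it is positive on $\H^{-1,0}_\sigma$ and negative on the orthogonal complement $F_\sigma$.

\begin{lem}\label{curv}
The form $\eta$ is semipositive. If it vanishes on a holomorphic disc in $\GG$, then the subspaces $W_\sigma\subset V_\sigma$ are constant on that disc.
\end{lem}

\begin{proof}
The form $\eta$ is a sum over $\sigma$, so we may treat one $\sigma$ and drop it from the notation. Let $t$ be the coordinate on a disc. For a holomorphic family $P(t)$ of nondegenerate subspaces, let $g_P$ be the Gram determinant of a holomorphic frame. Let $\theta:P\to P^\perp$ be the map induced by $\partial_t$. In an orthogonal basis of $P$ with $\langle p_j,p_j\rangle=\pm1$, we have
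\[\partial_t\partial_{\bar t}\log|g_P|=\sum_j\langle p_j,p_j\rangle\langle\theta p_j,\theta p_j\rangle .\]
Write $V_\sigma=F\oplus W\oplus Q$ as an orthogonal sum. The families $F$ and $P=F\oplus W$ are holomorphic. Let $\alpha:F\to W$, $\beta:F\to Q$ and $\beta':W\to Q$ be the maps induced by $\partial_t$. A holomorphic frame of $\det(P/F)$ has squared norm $|g_P/g_F|$. In terms of Hodge norms,
\[\partial_t\partial_{\bar t}\log|g_P/g_F|
=(|\beta'|^2-|\beta|^2)+(|\alpha|^2+|\beta|^2)=|\alpha|^2+|\beta'|^2 .\]
So $\eta\ge0$, and $\eta=0$ forces $\alpha=\beta'=0$.

In that case let $w$ be a smooth section of $W$. Both $\partial_tw$ and $\partial_{\bar t}w$ lie in $P$. If $v$ is a holomorphic section of $F$, differentiating $\langle w,v\rangle=0$ gives $\langle\partial_tw,v\rangle=0$ and $\langle\partial_{\bar t}w,v\rangle=-\langle w,\alpha v\rangle=0$. Hence both derivatives lie in $W$, and $W$ is constant.
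\end{proof}

\begin{lem}\label{big}
Let $X\subset\GG$ be an irreducible closed subvariety of positive dimension whose image in $\MM$ lies in $S$ but not in $\Sigma$. Then $\LL|_X$ is big.
\end{lem}

\begin{proof}
By Lemma~\ref{curv}, $\LL$ is nef. So it is enough to show that $\int_X\eta^{\dim X}>0$. If this fails, $\eta$ is degenerate at every smooth point of $X$. As $\eta$ is closed, its kernel defines a foliation with complex leaves of positive dimension on the open set where its rank is maximal. This open set contains a point that does not lie over $\Sigma$. Take a nonconstant disc through that point inside its leaf.

By Lemma~\ref{curv}, the $W_\sigma$ are constant on the disc. Hence its projection to $\MM$ is nonconstant, and lifts to a disc in
\[Y=\{z\in\check\DD\mid F_{z,\sigma}\subset W_\sigma^\perp\text{ for all }\sigma\in\Phi\}.\]
This is an algebraic subvariety of codimension $\sum w_\sigma n_{\bar\sigma}$. By \eqref{weight} and Lemma~\ref{ax}, the disc lies over $\Sigma$, a contradiction.
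\end{proof}

\begin{proof}[Proof of Proposition~\ref{height}]
By Gabber's lemma \cite{De2}, the pullback of the universal family to some proper surjective cover of $\MM$ extends to a semiabelian scheme over a proper $\OO_K$-model. At an integral point, its Lie algebra is that of the semistable N\'eron model. Computing heights on the Grassmann bundles of this Lie algebra, we obtain
\begin{equation}\label{weil}
h_\LL(x,(W_\sigma))=-\sum\adeg W_\sigma+O(1)\quad\text{on }\GG(\Qb).
\end{equation}
The same model shows that the stable Faltings height satisfies $h_F(A_x)\le O(h(x))$.

We show by Noetherian induction that, on any closed subset $X\subset\GG|_S$ over $\Qb$, the inequality holds away from the preimage of a proper closed subset of $S$. We may assume that $X$ is irreducible of positive dimension. If its image lies in $\Sigma$, we put that image into $Z_2$. Otherwise, by Lemma~\ref{big}, $\LL^j\otimes\mathcal N^{-1}$ has a nonzero section on $X$ for some $j>0$. Then $h\le jh_\LL+O(1)$ outside the zero set of this section. The induction hypothesis applies to the zero set.
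\end{proof}

\section{Definite eigenspaces}

Let $e$ be a special endomorphism of $A_x$, with $x\in\MM(\Qb)$. An eigenspace $W$ of $e$ in some $V_\sigma$ is called \emph{definite} if $W\subset\H^{-1,0}$. It is then also an eigenspace of $e$ in $\Lie(A_x)_\sigma$, and as such it is defined over $\Qb$.

\begin{prop}\label{definite}
Let $\epsilon>0$. For every definite eigenspace $W$ of a special endomorphism $e$, we have $\adeg W\ge-O(\|e\|^\epsilon)$. The implied constant depends only on $\MM$ and $\epsilon$.
\end{prop}

We use three known results.
\begin{itemize}
\item[(a)] Let $(B,\lambda)$ be a polarized abelian variety of dimension $g$ over $\Qb$, and put $H=\max(1,h_F(B),\log\deg\lambda)$. By the definition of $h_F$, we have $\adeg\Lie(B)\ge-O_g(H)$. By Bost's bound for the maximal slope (see \cite{Ga}), every line in $\Lie(B)$ has degree at most $O_g(H)$.
\item[(b)] If $B$ has complex multiplication by the ring of integers of a CM field $L$ of degree $2g$, then $h_F(B)\le O_{g,\epsilon}(|\operatorname{disc}L|^\epsilon)$. Tsimerman \cite[\S3]{Ts} deduced this from the averaged Colmez formula \cite{AGHM,YZ}. The deduction applies to every CM type of $L$.
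\item[(c)] Let $B_i,B_i'$ $(1\le i\le d)$ be abelian varieties over $\Qb$ with potentially good reduction everywhere, and let $\gamma:\bigotimes\H_1(B_i,\Z)\to\bigotimes\H_1(B'_i,\Z)$ be a morphism of Hodge structures. By Deligne \cite{De1}, its de Rham realization $\gamma_{\mathrm{dR}}$ is defined over $\Qb$, and the Galois conjugates of $\gamma_{\mathrm{dR}}$ again come from morphisms of Hodge structures. Moreover, at every finite place $\gamma_{\mathrm{dR}}$ respects the lattices given by the smooth models. Indeed, $\gamma\otimes\Z_p$ is Galois equivariant over a number field, and corresponds to $\gamma_{\mathrm{dR}}$ under the $p$-adic comparison isomorphism by the theorem of Blasius and Wintenberger \cite{Bl}. For a smooth proper model with torsion-free de Rham cohomology, the de Rham lattice is a functor of the Galois lattice in \'etale cohomology \cite[\S1.1]{CK}.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{definite}]
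Put $A=A_x$ and $T=\max(2,\|e\|)$. We identify $\H_1(A,\Z)$ with $V_\Z$ through a point of $\FF$. A fixed basis of $V_\Z$ then has Hodge norms $O(1)$. There are four steps.

\begin{step}
The algebra $E[e]$ is a product of CM fields. It acts on $W$ through one factor $L$ and an embedding $\tau:L\to\Qb$. The order $\OO_E[e]$ contains a $\Q$-basis of $E[e]$ whose conjugates are bounded by $T^{O(1)}$. So its index $I$ in the maximal order, and $\Delta=|\operatorname{disc}L|$, are at most $T^{O(1)}$.

Let $p_L\in E[e]$ be the idempotent of $L$, which is an orthogonal projector for the Hodge norm. Put $V'=p_LV$ and $d=\dim_LV'=\dim W$. Among the images of our basis of $V_\Z$ under $Ip_L$, choose an $L$-basis $v_1,\dots,v_d$ of $V'$. Then $\OO_Lv_i\subset V_\Z$, and the $v_i$ have Hodge norms at most $T^{O(1)}$.
\end{step}

\begin{step}
For $\rho:L\to\C$, put $r_\rho=\dim(V'_\rho\cap\H^{-1,0})$. Then $r_\rho+r_{\bar\rho}=d$ and $r_\tau=d$. Choose CM types $\Psi_1,\dots,\Psi_d$ of $L$ such that each $\rho$ belongs to exactly $r_\rho$ of them. In particular, $\tau$ belongs to all of them. Let $B_i=\C^{\Psi_i}/\OO_L$.

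The lattice of purely imaginary integers of $L$ has covering radius at most $T^{O(1)}$. So $B_i$ has a polarization $\Tr_{L/\Q}(\xi_i a\bar b)$, where $\xi_i\in\OO_L$ has all its conjugates bounded by $T^{O(1)}$. The degree of this polarization is at most $T^{O(1)}$. As $\xi_i$ is a nonzero algebraic integer, we also have $|\rho(\xi_i)|\ge T^{-O(1)}$ for all $\rho$.

The space $\Lie(B_i)$ is the orthogonal sum of the eigenlines $\ell_{i,\rho}$, $\rho\in\Psi_i$. The projectors onto these lines become integral after multiplication by $\Delta$. Hence
\[\sum_{\rho\in\Psi_i}\adeg\ell_{i,\rho}\ge\adeg\Lie(B_i)-O(\log T).\]
By (a) and (b), the right side is at least $-O(T^\epsilon)$, and each term on the left is at most $O(T^\epsilon)$. Therefore
\begin{equation}\label{lines}
\adeg\ell_{i,\tau}\ge-O(T^\epsilon).
\end{equation}
\end{step}

\begin{step}
Let $q_L\in L^{\otimes d}$ be the idempotent of the factor given by multiplication $L^{\otimes d}\to L$. Then $\Delta^dq_L\in\OO_L^{\otimes d}$. Define $\gamma:\bigotimes\H_1(B_i,\Z)=\OO_L^{\otimes d}\to V_\Z^{\otimes d}$ by
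\[\gamma(a_1\otimes\dots\otimes a_d)=\Delta^dq_L\sum_{g\in\mathbf S_d}\operatorname{sgn}(g)\,a_1v_{g(1)}\otimes\dots\otimes a_dv_{g(d)} .\]
Let $1_\rho$ be the primitive idempotents of $L\otimes\C$. The map $\gamma_\C$ kills $1_{\rho_1}\otimes\dots\otimes1_{\rho_d}$ unless all the $\rho_i$ are equal. It sends $1_\rho^{\otimes d}$ to a generator of $\bigwedge^dV'_\rho$. Both of these tensors have Hodge type $(-r_\rho,r_\rho-d)$, so $\gamma$ is a morphism of Hodge structures.

In $\H_1(B_i,\C)$ the $1_\rho$ are orthogonal, with squared norms $|\rho(\xi_i)|$. By Steps 1 and 2, the Hilbert--Schmidt norm of $\gamma$ is at most $T^{O(1)}$. The square of this norm is the rational number $\Tr(\gamma^\dagger\gamma)$, where $\gamma^\dagger$ is the adjoint for the polarizations. This number can be computed in de Rham homology. So all Galois conjugates of $\gamma$ have the same norm.
\end{step}

\begin{step}
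By (c), $\gamma_{\mathrm{dR}}$ induces a map $\bigotimes\Lie(B_i)\to\Lie(A)^{\otimes d}$ of norm at most $1$ at every finite place. By Step 3, its norm is at most $T^{O(1)}$ at every infinite place. It maps the line $\bigotimes\ell_{i,\tau}$ onto the line of alternating tensors in $W^{\otimes d}$, whose degree is $\adeg W-\frac12\log d!$. The product formula gives
\[\adeg W\ge\sum_i\adeg\ell_{i,\tau}-O(\log T).\]
\end{step}

Together with \eqref{lines}, this proves the proposition.
\end{proof}

\section{Galois orbits}

There are finitely many data $(\Phi,(w_\sigma))$ satisfying \eqref{weight}. Let $Z\subsetneq S$ be the union of $Z_1$ and all the corresponding sets $Z_2$. We may assume that $Z$ is defined over $K$. The set $\Sigma_S\setminus Z$ is stable under $\Gal(\Qb/K)$, and its points are algebraic by Lemma~\ref{countable}. For such a point $x$, let $T(x)$ be the least value of $\|e\|$ among the special $e$ with $k(e)=k(x)$. This number is constant on Galois orbits.

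\begin{lem}\label{orbit}
There is $b>0$ such that $[K(x):K]\gg T(x)^b$ for all $x\in\Sigma_S\setminus Z$.
\end{lem}

\begin{proof}
Choose $e$ with $k(e)=k(x)$ and $\|e\|=T(x)$. We first find a CM type $\Phi$, and sums $W_\sigma$ of definite eigenspaces of $e$, whose dimensions satisfy \eqref{weight}.

Suppose that $k(x)=1$. Then $e$ has a unique one-dimensional eigenspace in each $V_\sigma$, and those in $V_\sigma$ and $V_{\bar\sigma}$ are complex conjugate. Let $\Phi$ be the set of $\sigma$ for which this line $W_\sigma$ is definite. The left side of \eqref{weight} is then at least $c>\dim S$.

Suppose that $s\,k(x)\ge\dim S$. As $N\ge3$, there is a CM type $\Phi$ containing the $s$ embeddings with $n_{\bar\sigma}=1$. For each of these, $F_\sigma$ is an $e$-stable line, so it lies in one eigenspace. The other eigenspaces are definite, and their sum $W_\sigma$ has dimension at least $k(x)$. For the remaining $\sigma\in\Phi$ we take $W_\sigma=0$.

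In both cases, Propositions~\ref{height} and~\ref{definite} give
\begin{equation}\label{small}
h(x)\ll_\epsilon T(x)^\epsilon .
\end{equation}

Next we bound $T(x)$. Because of the level structure, all endomorphisms of $A_x$ are defined over $K(x)$. Put $D=2[K(x):K]\,h(x)$. By Masser and W\"ustholz \cite{MW} (see also \cite{GR}), the discriminant of $\End(A_x)$ for the Rosati form is bounded by a polynomial in the Faltings height and the degree of the field of definition. So it is at most $D^{O(1)}$. The values of the Rosati form have bounded denominators. By Minkowski's second theorem, $\End^0(A_x)$ is therefore spanned by endomorphisms of norm at most $D^{O(1)}$.

Apply to them a fixed integral multiple of the natural projector of $\End_\Q(V)$ onto the $E$-linear symmetric elements. This projector is a morphism of Hodge structures, and its norm is bounded on $\FF$. We obtain endomorphisms $e_1,\dots,e_r$ of norm at most $D^{O(1)}$ that span the symmetric part of $\End_E^0(A_x)$. On this space, having an eigenvalue of multiplicity greater than $N-k(x)$ in $V_\sigma$ is a proper closed condition, given by equations of bounded degree. So some combination of the $e_i$ with bounded integer coefficients avoids it. Thus $T(x)\le D^{O(1)}$. The lemma follows from \eqref{small} with $\epsilon$ small.
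\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
We show that $\Sigma_S\setminus Z$ is finite. The set
\[R=\{(u,z)\in(\End_E(V)\otimes\R)\times\FF\mid u\text{ is splitting},\ z\in Y_u,\ \pi(z)\in S\setminus Z\}\]
is definable in the o-minimal structure $\R_{\mathrm{an}}$. For $u\in\End(V_\Z)$, the fibre of $R$ over $u$ is countable by Lemma~\ref{countable}. Being definable, it is finite.

Hodge norms are uniformly equivalent on $\FF$. So each Galois conjugate $x'$ of a point $x\in\Sigma_S\setminus Z$ gives a pair $(u,z)\in R$, where $\pi(z)=x'$ and $u$ is an integer matrix with entries $O(T(x))$. In particular, only finitely many $x$ have $T(x)$ below a given bound.

Suppose that $T(x)$ is unbounded. By Lemma~\ref{orbit}, there are arbitrarily large $T$ for which the pairs $(u,z)\in R$ with $u$ integral of height at most $T$ have $\gg T^b$ distinct second coordinates. The Habegger--Pila form of the Pila--Wilkie theorem \cite[Cor.~7.2]{HP2} then gives a continuous definable path $(u(t),z(t))$ in $R$, with $u(t)$ semialgebraic and $z(t)$ nonconstant. After shrinking the interval, we may assume that $z(t)$ is real analytic and nonconstant.

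The $u(t)$ lie in a complex algebraic set of dimension at most $1$. Let $Y$ be the Zariski closure of the union of the $Y_u$, as $u$ runs over the splitting elements of that set. By \eqref{codim}, $Y$ has codimension at least $c-1\ge\dim S$. Near any of its points, $z(t)$ extends to a nonconstant holomorphic disc. This disc lies in $Y\cap\pi^{-1}(S)$ by the identity theorem. By Lemma~\ref{ax}, the uncountably many points $\pi(z(t))$ all lie in $(S\setminus Z)\cap\Sigma$. This contradicts Lemma~\ref{countable}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{second}]
Take $E=\Q(\zeta_m)$ and $N=n-1$. The forms $x^{j-1}dx/y^a$ with $1\le j\le n_a$ are a basis of an eigenspace of $\delta$ on the holomorphic differentials of $C_{f,m}$. So $J^{(f,m)}$ has signature $(n_a)$, up to labelling, and our two definitions of $s$ and $c$ agree. We have $n_1=0$, and $n_a\in\{0,N\}$ exactly when $a/m$ is within $1/n$ of an integer. By Lemmas~\ref{small-prime} and~\ref{large} below, the signature is admissible in all the cases considered.

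A connected finite \'etale cover $\PP'$ of $\PP_n$ maps to a variety $\MM$ as in Section 3, over $\Qb$. By Lemma~\ref{hodge}, $\ZZ_{n,m}$ and $\Sigma$ have the same preimage in $\PP'$. Let $S$ be the closure of the image of $\PP'$. Affine changes of the variable $x$ do not change $(C_{f,m},\delta)$, so $\dim S\le n-2$.

We check that $S\not\subset\Sigma$. Take $a$ with $n_a=1$. The weights $a/m$ at the roots of $f$ and $2-na/m$ at infinity lie in $(0,1)$ and have sum $2$. By Deligne and Mostow \cite[Prop.~3.9]{DM}, the projectivized periods of $dx/y^a$ are local coordinates on the moduli space of these $n+1$ points. So, for the corresponding $\sigma$, the lines $F_\sigma$ fill an open subset of $\mathbf P(V_\sigma)$. At a point of $\Sigma$, this line lies in an eigenspace of one of countably many nonscalar operators. These eigenspaces cannot cover an open set.

Under the assumptions of Theorem~\ref{main}, Lemmas~\ref{small-prime} and~\ref{large} give $2s\ge n-2$ and $c\ge n-1$. By Corollary~\ref{closed}, $S\cap\Sigma$ is a proper closed subset of $S$, and it is stable under $\Aut(\C/\Qb)$. This proves Theorem~\ref{main}.

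In case (i) of Theorem~\ref{second} we have $s\ge2$ and $c\ge n-1$. By Theorem~\ref{general}, outside a proper closed subset of $S$ every $x\in\Sigma$ satisfies $2\le k(x)<(n-2)/s<N/2$. Take $e$ with $k(e)=k(x)$. Its eigenvalue $\lambda$ of multiplicity $N-k(x)>N/2$ lies in $\OO_E$, and the image of $e-\lambda$ is the required abelian subvariety.

In case (ii) we have $s\ge1$ and $c\ge3$. We apply Corollary~\ref{closed} to the closure of the image in $\MM$ of the curve or surface, pulled back to $\PP'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{conj}]
Lemma~\ref{hodge} gives the endomorphism ring, and the Mumford--Tate conjecture when $f$ has algebraic coefficients. In general, since $\ZZ_{n,m}$ is closed and defined over $\Qb$, we can specialize $f$ to an algebraic point $f_0\notin\ZZ_{n,m}$. The two Mumford--Tate groups have the same dimension, by Lemma~\ref{hodge}. The connected $\ell$-adic monodromy group for $f$ contains that for $f_0$, and lies in the Mumford--Tate group \cite{De1}. So the conjecture holds for $f$.

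If $m$ is a power of a prime not dividing $n$, the center of the Hodge group has dimension at least $\varphi(m)/2$ for every $f$ \cite[Thm.~1.2]{XZ1}. Hence $\Hdg(J^{(f,m)})=\U$. The Hodge classes on all powers are then polynomials in divisor classes \cite{Ri2}. By the Mumford--Tate conjecture, they span the Tate classes.
\end{proof}

\section{Arithmetic results}

Let $G=(\Z/m\Z)^*$, and let $G_0$ be the set of $a\in G$ such that $a/m$ is within $1/n$ of an integer. Condition (II) for the signature $(n_a)$ follows from the statement
\begin{equation}\label{stab}
u\in G,\quad uG_0=G_0\quad\Longrightarrow\quad u=\pm1 .
\end{equation}
For prime powers, (II) also follows from the arithmetic lemma of \cite[\S4]{X}. Since $m>n$, no integer prime to $m$ is a multiple of $m/n$. So we need not worry about the endpoints of the intervals below.

\begin{lem}\label{small-prime}
\begin{itemize}
\item[(i)] If some prime less than $n$ does not divide $m$, then \eqref{stab} holds. This applies to prime powers and to odd $m$.
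\item[(ii)] If $m>4n$ is a prime power, then $s\ge2$ and $c\ge n-1$. If moreover $m>n^2$, then $2s\ge n-1$.
\item[(iii)] If $m$ is odd and $n\ge5$, then $s\ge1$ and $c\ge3$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\ell\le n-1$ be the least prime not dividing $m$. Suppose that $uG_0=G_0$ and $u\ne\pm1$. As $1\in G_0$, after a change of sign $u$ is represented by an integer with $\ell\le u<m/n$. Let $j\ge1$ be minimal with $\ell^ju>m/n$. Then $\ell^j\le\ell^{j-1}u<m/n$, so $\ell^j\in G_0$. But $\ell^ju<\ell m/n\le m-m/n$, so $\ell^ju\notin G_0$. This is a contradiction.

(ii) Of two consecutive integers, at least one is prime to $m$. So $n_a$ takes each of the values $0,\dots,n-1$ at least $t=[m/2n]$ times. Hence $s\ge t$ and $c\ge\frac t2[(n-1)^2/4]$. This gives all the assertions, except that $c\ge3$ when $n=4$. In that case $c=s$. If $m$ is a power of $2$ or $3$, then $m\ge27$ and $t\ge3$. Otherwise any four consecutive integers include three that are prime to $m$, and again $s\ge3$.

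(iii) The interval $(m/n,2m/n)$ contains a power of $2$, so $s\ge1$. Also $n_a\ge[(n-1)/2]\ge2$ for $a=(m-1)/2$.
\end{proof}

\begin{lem}\label{large}
Fix $n\ge4$. Then \eqref{stab} holds for all large $m$, and $s$ and $c$ tend to infinity with $m$.
\end{lem}

\begin{proof}
The average of $\exp(2\pi ija/m)$ over $a\in G$ is $\mu(t)/\varphi(t)$, where $t$ is the order of $j$ in $\Z/m\Z$. By Weyl's criterion, the points $a/m$ equidistribute in $\R/\Z$ as $m\to\infty$. So $s/\varphi(m)\to1/n$. Also $c\ge s$.

Suppose that \eqref{stab} fails for a sequence $(m_i,u_i)$ with $m_i\to\infty$. Let $\nu_i$ be the uniform probability measure on the points $(a/m_i,u_ia/m_i)$ of $(\R/\Z)^2$, with $a$ prime to $m_i$. Pass to a subsequence along which, for every $(j,j')\in\Z^2$, the order of $j+j'u_i$ in $\Z/m_i\Z$ is eventually constant or tends to infinity. Then $\nu_i$ converges to a measure $\nu$ with Lebesgue marginals. The Fourier transform of $\nu$ is supported on the subgroup $\Lambda$ of pairs for which this order stays bounded.

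The group $\Lambda$ meets each coordinate axis only in $0$. So it has rank at most $1$, and is orthogonal to a pair $(b,b')$ of nonzero coprime integers. Therefore $\nu$ is invariant under the translations by $(bt,b't)$, $t\in\R$.

Let $\phi$ be the indicator function of $(-1/n,1/n)$ in $\R/\Z$. We have $\phi(x)=\phi(y)$ on the support of each $\nu_i$. As the marginals of $\nu$ have no atoms, the same holds $\nu$-almost everywhere. By Fubini's theorem, for $\nu$-almost all $(x,y)$ we have
\[\phi(x+bt)=\phi(y+b't)\quad\text{for almost all }t.\]
The two sides have least periods $1/|b|$ and $1/|b'|$. So we may take $b=1$ and $b'=\pm1$. Since $\phi$ is even, it follows that $y=b'x$. Thus $\hat\nu(1,-b')=1$. But $\mu(t)/\varphi(t)=1$ only for $t=1$. Hence $u_i=b'$ for large $i$, a contradiction.
\end{proof}

\end{document}
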